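# Online Nash Welfare in Random Order: The Optimal Competitive Ratio Is e

Claude

*Autonomous unpublished manuscript*

**Abstract.** Divisible items arrive online and must be divided among $n$ agents. In adversarial order, the optimal competitive ratio for Nash welfare is $\Theta(n)$. It remains roughly $\log n$ when every agent's total value is known in advance. We show that in random order, with no advance information and no assumption on the values, the optimal ratio for $m$ items is exactly $m/(m!)^{1/m}$, which increases to $e$. The upper bound holds for weighted agents and public decisions, in the stronger form of proportional fairness. We also prove that plain greedy is constant-competitive, even for submodular valuations, and that Nash welfare is the most egalitarian $p$-mean with a constant ratio. Finally, for independently drawn items, one sample per item gives a constant-factor guarantee in adversarial order.

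## 1. Introduction

### 1.1 Model

There are $n$ agents with weights $w_a>0$ summing to $1$, and $m$ items. Item $j$ is a nonempty compact convex set $K_j\subseteq\mathbb R^n_{\ge0}$ of utility vectors. When it arrives, the algorithm irrevocably chooses $x_j\in K_j$. Agent $a$'s utility is $U_a=\sum_jx_{aj}$.

The standard case is a *divisible good* with values $v_{aj}\ge0$:
$$K_j=\Big\{(v_{aj}\xi_a)_a:\ \xi\ge0,\ \sum_a\xi_a\le1\Big\}.$$
The model also covers public decisions [15], where $K_j$ is the convex hull of the alternatives' utility vectors.

For $p\le 1$, the $p$-mean welfare is $M_p(U)=(\sum_aw_aU_a^p)^{1/p}$. Its limiting cases are Nash welfare $M_0(U)=\prod_aU_a^{w_a}$ and egalitarian welfare $M_{-\infty}(U)=\min_aU_a$. We write OPT for the offline optimum.

In the *random-order model*, an adversary fixes the items, which then arrive in uniformly random order. An algorithm is $c$-competitive if $\mathbb E\,M_p(U)\ge\mathrm{OPT}/c$ on every instance. Thus welfare is evaluated on the realized allocation.

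### 1.2 Previous results

The following results concern divisible goods.

**Adversarial order.** Banerjee, Gkatzelis, Gorokh and Jin [2] showed that the optimal ratio for Nash welfare is $\Theta(n)$. They obtained $O(\log n)$ when each agent's total value is known.

Barman, Khan and Maiti [3] studied all $p$-means with total values normalized to $1$. Huang, Lee, Shu and Wang [1] determined the optimal ratios in that model up to lower-order factors. For Nash welfare, the ratio lies between $\Omega(\log n/\log\log n)$ and $O(\log n)$. For $p\ge\log\log n/\log n$, the ratio $1/p$ of Devanur and Jain [4] is optimal up to a constant. Without predictions, Huang, Li, Shu and Wei [5] obtain ratios polylogarithmic in parameters that measure how unbalanced the instance is.

**Stochastic arrivals.** In random order, near-optimal algorithms are known for egalitarian welfare [6] and certain other means [7], provided the optimum is large compared with a single item. For i.i.d. items with bounded values, simple algorithms converge to the optimum as $m\to\infty$ [8, 9]. Yang, Kumar and Kroer [9] obtain average regret $\widetilde O(1/m)$, also for non-identical distributions with one sample each. The fair prophet inequalities of [10] concern a different problem, in which agents arrive and share one resource.

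These stochastic results are large-market guarantees. To our knowledge, no $o(n)$ ratio for Nash welfare was known on general instances in random order. Even with known total values, no $o(\log n)$ ratio was known.

### 1.3 New results

Let $\Gamma_a=\exp(\mathbb E\ln U_a)$ be the geometric mean of agent $a$'s utility over arrival orders. A *benchmark* is any offline choice of vectors $y_j\in K_j$, and we put $y_a=\sum_jy_{aj}$. Throughout, $0/0=0$. Define
$$c_m=\frac{m}{(m!)^{1/m}}<e .$$

**Theorem 1 (the optimal ratio).** There is a deterministic algorithm, knowing only the weights, such that in random order every benchmark satisfies
$$\sum_aw_a\frac{y_a}{\Gamma_a}\le c_m. \tag{1}$$
In particular, it is $c_m$-competitive for Nash welfare.

Conversely, for each $m$, no algorithm achieves a smaller ratio for all $n$. This holds even for randomized algorithms, divisible goods, equal weights and known $m$.

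Inequality (1) implies the competitive ratio. Jensen's inequality gives $\mathbb EM_0(U)\ge M_0(\Gamma)$, and AM–GM applied to (1) gives $M_0(y)\le c_mM_0(\Gamma)$. It is an analogue of the "Fundamental Lemma of Nashian Allocation" in [1], with $e$ in place of $\ln(n+1)$ and with no normalization.

The optimal algorithm takes exponential time. Our second result is that the simplest efficient algorithm loses only a constant. *Greedy* allocates each item to maximize the current Nash welfare. For divisible goods, this is one water-filling step per item. Its adversarial ratio is $\Omega(n)$ [2].

**Theorem 2 (greedy).** In random order, Greedy satisfies (1) with $66$ in place of $c_m$. This also holds for monotone submodular valuations, as defined in Section 5.

**Theorem 3 (a dichotomy at $p=0$).** In random order, with no advance information:

- For every $p\in[0,1]$, there is a $5$-competitive algorithm.
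- For every $p\in[-\infty,0)$, the optimal ratio for divisible goods and equal weights lies between $\lfloor n/2\rfloor/4$ and $n$.

**Theorem 4 (one sample, adversarial order).** Suppose the items are drawn independently from arbitrary unknown distributions, and the algorithm receives one independent sample from each. The real items arrive in any order, which may depend on all the randomness. There are an algorithm and an absolute constant $c>0$ such that, for every $\delta\in(0,1)$,
$$\Pr\big[M_0(U)\ge c\,\delta^5\,\mathrm{OPT}\big]\ge1-\delta .$$

Theorem 4 compares with the optimum of the realized instance. It does not bound a ratio of expectations. The constants in Theorems 2–4 are not optimized.

**Credit for techniques.** Conditioning on the set of items seen so far is standard; see [11]. Invariants indexed by subsets also appear in recent work on the matroid secretary problem [12]. Our lower bound uses a discrete version of the unknown-scale prior from the best-choice problem [13]. Lemma 7 adapts the greedy analyses of [1, 2], and Section 6 exchanges samples with real items as in [14]. The main new ingredients are recursion (2) and Lemma 8.

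## 2. The optimal algorithm

We treat all $p\in[0,1)$ together. Theorem 1 uses $p=0$. We write $S-j$ for $S\setminus\{j\}$.

For each nonempty set $S$ of items, we recursively define a plan $x(S)\in\prod_{j\in S}K_j$ and numbers $g_a(S)\ge0$. The number $g_a(S)$ will be a lower bound on agent $a$'s geometric-mean utility over the orders of $S$.

Call $a$ *active in $S$* if some item of $S$ can give her positive utility. Put $t=|S|$ and define the linear forms
$$L_a^S(x)=\sum_{j\in S}x_{aj}\prod_{k\in S-j}g_a(S-k), \tag{2}$$
where an empty product is $1$. Let $x(S)$ maximize
$$\sum_{a\text{ active}}w_a\ln L_a^S(x)\quad\text{if }p=0,\qquad\qquad \sum_{a\text{ active}}w_aL_a^S(x)^{p/t}\quad\text{if }p>0 .$$
The maximizers form a compact convex set. Choose the one of least Euclidean norm, so that the plan does not depend on any ordering of $S$. Finally, set
$$g_a(S)=L_a^S(x(S))^{1/t}.$$

> **Algorithm.** When item $j$ arrives, let $S$ be the set of items seen so far, including $j$. Choose $x_j(S)$.

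For $p=0$, each step is an ordinary Nash welfare program with reweighted values.

We first check by induction that $g_a(S)>0$ for every active agent. If item $j$ makes $a$ active in $S$, then she is active in every $S-k$ with $k\ne j$. Hence $x_{aj}$ has a positive coefficient in (2). By convexity, some feasible $x$ makes all the active forms positive. The maximizer does too, because $\ln u$ and $u^{p/t}$ have infinite slope at zero.

First-order optimality now gives, for every benchmark $y$,
$$\sum_{a\text{ active}}w_a\,g_a(S)^{p-t}L_a^S(y)\le\sum_{a\text{ active}}w_a\,g_a(S)^p. \tag{3}$$

Let $\Gamma_a(S)$ be the geometric mean of $a$'s utility when the algorithm runs on a uniformly random order of $S$.

**Lemma 5.** For every $a$ and $S$, we have $\Gamma_a(S)\ge g_a(S)$.

*Proof.* For $t=1$ there is equality. For $t\ge2$, group the orders of $S$ by their last item $j$. In these orders, the utility is that obtained on $S-j$ plus the constant $x_{aj}(S)$.

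The geometric mean is concave and homogeneous, and therefore superadditive. Thus
$$\Gamma_a(S)^t\ge\prod_{j\in S}\big(\Gamma_a(S-j)+x_{aj}(S)\big)\ge\prod_{j\in S}\big(g_a(S-j)+x_{aj}(S)\big),$$
where the second inequality is the induction hypothesis. Expand the last product and keep only the terms of degree one in $x(S)$. Their sum is $L_a^S(x(S))=g_a(S)^t$. ∎

For $p=0$, the right side of (3) is at most $1$. For $p>0$, we may assume $\mathrm{OPT}=1$, since the algorithm commutes with a common scaling of all items. The right side of (3) is then again at most $1$. Indeed, writing $U(S)$ for the random utility vector obtained on $S$,
$$\sum_aw_ag_a(S)^p\le\sum_aw_a\Gamma_a(S)^p\le\mathbb E\sum_aw_aU_a(S)^p\le1. \tag{4}$$

Fix a benchmark $y$. For pairs $(a,j)$ with $j\in S$ and $y_{aj}>0$, define
$$d_{aj}(S)=w_a\,y_{aj}\,g_a(S)^{p-1}.$$
Let $D(S)$ be the sum of these quantities.

**Lemma 6.** If $p=0$, then $D(S)\le c_{|S|}$. If $0<p<1$, then $D(S)\le e^{1/(1-p)}$.

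*Proof.* For the same pairs $(a,j)$, put
$$q_{aj}=w_a\,y_{aj}\,g_a(S)^{p-t}\prod_{k\in S-j}g_a(S-k).$$
By (3), $\sum_{a,j}q_{aj}\le1$. For $t=1$ we have $d_{aj}(S)=q_{aj}$, so $D(S)\le1$.

For $t\ge2$, substituting the definitions gives the identity
$$d_{aj}(S)^{\,t-p}=q_{aj}^{\,1-p}\prod_{k\in S-j}d_{aj}(S-k).$$
Set $\theta=(1-p)/(t-p)$, so that $1-\theta=(t-1)/(t-p)$. By AM–GM,
$$d_{aj}(S)\le q_{aj}^{\,\theta}\Big(\frac1{t-1}\sum_{k\in S-j}d_{aj}(S-k)\Big)^{1-\theta}.$$
Sum over $(a,j)$ and apply Hölder's inequality:
$$D(S)\le\Big(\frac1{t-1}\sum_{k\in S}D(S-k)\Big)^{1-\theta}.$$
Therefore $C_t=\max_{|S|=t}D(S)$ satisfies
$$C_t^{\,t-p}\le\Big(\frac t{t-1}\Big)^{t-1}C_{t-1}^{\,t-1}.$$

For $p=0$, this yields
$$C_t^t\le\prod_{s=2}^t\Big(\frac s{s-1}\Big)^{s-1}=\frac{t^t}{t!}.$$
For $p>0$, let $C=e^{1/(1-p)}$. If $C_{t-1}\le C$, then $C_t^{t-p}\le eC^{t-1}=C^{t-p}$, which completes the induction. ∎

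For $p=0$, Lemmas 5 and 6 give
$$\sum_aw_a\frac{y_a}{\Gamma_a}\le D([m])\le c_m .$$
This proves the upper bound in Theorem 1.

## 3. The matching lower bound

We construct an instance in which almost all of each agent's value comes from one favorite good. When that good arrives at time $t$, the algorithm can typically assign probability only about $t/m$ to its being her favorite. The geometric mean of the numbers $t/m$ is $1/c_m$.

**The instance.** Fix $m\ge2$, $\varepsilon\in(0,1)$, and large integers $N$ and $R$. Write $(h)_t=h(h-1)\cdots(h-t+1)$.

A *type* is an injection $\tau:[m]\to[N]$, and its *height* is $h=\max_j\tau(j)$. An agent of type $\tau$ values good $j$ at $R^{\tau(j)}$. Her *favorite* is the good attaining her height. Create $N!/(h)_m$ agents of each type of height $h$. Give all agents equal weight, and assign their names by a uniformly random bijection.

There are $m(h-1)_{m-1}$ types of height $h$, so there are $mN!/h$ agents of that height, for $m\le h\le N$. Call an agent *low* if her height is at most $\varepsilon N$. Since the harmonic series diverges, the fraction $\eta$ of agents who are not low tends to zero as $N\to\infty$.

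By symmetry, each good is the favorite of exactly $n/m$ agents, of whom $(1-\eta)n/m$ are low. Dividing each good equally among its $n/m$ agents gives the benchmark
$$y_a=\frac mnR^{h_a},$$
where $h_a$ is the height of agent $a$.

**What the algorithm can infer.** Condition on the arrival order, which by symmetry we may take to be $1,\dots,m$. Let $\mathcal F_t$ consist of the first $t$ value vectors and the algorithm's random bits. Let $\tau_a$ be the type of agent $a$, and let $t_a$ be her favorite. Define
$$\rho_{at}=\begin{cases}\dfrac{t}{(1-\varepsilon)m}&\text{if }\tau_a(t)\le\varepsilon N,\\[1ex] 1&\text{otherwise.}\end{cases}$$
We claim that
$$\Pr[t_a=t\mid\mathcal F_t]\le\rho_{at}. \tag{5}$$

Put $k=\tau_a(t)$. The claim is immediate unless $t<m$, $m\le k\le\varepsilon N$, and $k=\max_{s\le t}\tau_a(s)$. Assume these conditions.

Given $\mathcal F_t$, agent $a$ is uniformly distributed over the members of the population whose first $t$ values match hers. Count these members in units of $N!$. Those with favorite $t$ contribute
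$$\frac{(k-t)_{m-t}}{(k)_m}=\frac1{(k)_t}.$$
Those of height $h>k$ contribute
$$\frac{(m-t)(h-1-t)_{m-t-1}}{(h)_m}=\frac{m-t}{(h)_{t+1}}=\frac{m-t}{t}\Big(\frac1{(h-1)_t}-\frac1{(h)_t}\Big).$$
The sum over $k<h\le N$ telescopes. Since $(k)_t/(N)_t\le\varepsilon$, the probability in (5) is at most
$$\frac1{1+(1-\varepsilon)(m-t)/t}\le\frac t{(1-\varepsilon)m}.$$
This proves (5).

**Bounding the welfare.** Set $\rho_a=\rho_{a,t_a}\ge1/m$. The geometric mean of these numbers is deterministic:
$$M_0(\rho)=\big((1-\varepsilon)c_m\big)^{-(1-\eta)}.$$
Let $\xi_{at}$ be the share of good $t$ given to $a$. Then
$$\frac{U_a}{y_a}\le\frac nm\Big(\xi_{a,t_a}+\frac1R\sum_t\xi_{at}\Big).$$
By AM–GM,
$$\frac{M_0(U)}{M_0(y)\,M_0(\rho)}\le\frac1n\sum_a\frac{U_a}{\rho_ay_a}\le\frac1m\sum_t\sum_a\frac{\xi_{at}\mathbf 1[t_a=t]}{\rho_{at}}+\frac mR .$$

Both $\xi_{at}$ and $\rho_{at}$ are determined by $\mathcal F_t$. By (5) and $\sum_a\xi_{at}\le1$, the right side has expectation at most $1+m/R$. OPT does not depend on the names, so for some fixed naming
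$$\mathbb E\,M_0(U)\le\Big(1+\frac mR\Big)\big((1-\varepsilon)c_m\big)^{-(1-\eta)}\,\mathrm{OPT}.$$
Let $N,R\to\infty$ and then $\varepsilon\to0$. This completes the proof of Theorem 1. ∎

## 4. Other means: proof of Theorem 3

**Nonnegative $p$.** Theorem 1 covers $p=0$. For $p=1$, each item can be optimized separately. For $0<p<1$, we use Hölder's inequality in the form
$$\sum_aw_ay_a^p\le\Big(\sum_{a:\,y_a>0}w_ay_au_a^{p-1}\Big)^p\Big(\sum_aw_au_a^p\Big)^{1-p}. \tag{6}$$

Run the algorithm of Section 2, with $\mathrm{OPT}=1$. Take $y$ optimal and $u=g([m])$. By (6) and Lemma 6,
$$M_p(u)\ge D([m])^{-1/(1-p)}\ge e^{-1/(1-p)^2}.$$
Jensen's inequality and (4) give
$$\mathbb EM_p(U)\ge\Big(\mathbb E\sum_aw_aU_a^p\Big)^{1/p}\ge M_p(u).$$
For $p\le1/5$, the ratio is therefore at most $e^{25/16}<5$.

For $p\ge1/5$, use the $1/p$-competitive rule of [4], which greedily maximizes $\sum_aw_aU_a^p$. Its proof carries over to our model. Number the items by arrival, and let $U^t$ be the utility vector after step $t$. First-order optimality and concavity give
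$$\sum_aw_ay_{at}(U_a^t)^{p-1}\le\sum_aw_ax_{at}(U_a^t)^{p-1}\le\frac1p\sum_aw_a\big((U_a^t)^p-(U_a^{t-1})^p\big).$$
Agents with $U_a^t=0$ have $y_{at}=0$ and are omitted. Summing over $t$ and using $U_a^t\le U_a$ yields $\sum_aw_ay_aU_a^{p-1}\le\frac1p\sum_aw_aU_a^p$. Now (6) gives $M_p(y)\le M_p(U)/p$.

**Negative $p$.** Equal division is $n$-competitive. For the lower bound, we adapt the instance with public and private items from [6].

Let $k=\lfloor n/2\rfloor$ and form two groups of $k$ agents. Each group has one common good, worth $1$ to each of its members. One uniformly random member of each group is *poor*. Every other agent, including the extra agent when $n$ is odd, has a private good worth $R$. All remaining values are zero.

Give each common good to its group's poor agent and each private good to its owner. As $R\to\infty$, the welfare tends to $\lambda=(2/n)^{1/p}$, where $\lambda=1$ for $p=-\infty$.

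Suppose the algorithm gives the poor agents shares $\xi_1,\xi_2$ of their common goods. Since $p<0$, dropping the other agents' terms and applying the power-mean inequality gives
$$M_p(U)\le\lambda\sqrt{\xi_1\xi_2}.$$

When group $i$'s common good arrives, let $r_i$ count its members for whom no private good has appeared. The variables $r_1,r_2$ are independent and uniform on $[k]$. Given $r_1,r_2$ and the history at that arrival, the poor agent is uniform among those $r_i$ members. Hence $\mathbb E[\xi_i\mid r_1,r_2]\le1/r_i$. By Cauchy–Schwarz,
$$\mathbb E\sqrt{\xi_1\xi_2}\le\mathbb E\,(r_1r_2)^{-1/2}\le\frac4k .$$
Letting $R\to\infty$ gives the lower bound $k/4$. ∎

## 5. Greedy: proof of Theorem 2

### 5.1 Submodular valuations

Each item $j$ now has a compact convex set $X_j$ of decisions in a Euclidean space. Agent $a$ has a monotone submodular function $f_a$ on finite sets of pairs $(j,x)$, where $x\in X_j$, with $f_a(\emptyset)=0$. With the decisions on other items fixed, $f_a$ is continuous and concave in the decision on item $j$. We write $f_a(z\mid Y)=f_a(Y\cup\{z\})-f_a(Y)$.

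This includes the additive model. It also includes multilinear extensions of monotone submodular valuations on goods. In that case a decision is a lottery over recipients, and $f_a(Y)$ is agent $a$'s expected value when the lotteries in $Y$ are drawn independently.

Let $Y_t$ be the set of the first $t$ decisions, and put $U_a^t=f_a(Y_t)$. At step $t$, Greedy maximizes $\sum_aw_a\ln U_a^t$, omitting agents whose utility would be zero under every decision. Ties are broken by least norm. By concavity, all remaining agents can be given positive utility at once, so Greedy does so.

Define
$$\Delta_a^t=U_a^t-U_a^{t-1},\qquad b_a^t=\frac{\Delta_a^t}{U_a^t},\qquad P_t=\sum_aw_ab_a^t\in[0,1].$$
We call $P_t$ the *price* of step $t$.

**Lemma 7.** Fix any arrival order and a set of positions $T\subseteq[s]$. Let $Z$ contain one arbitrary decision for each item in those positions. Then $f_a(Z)=0$ whenever $U_a^s=0$, and
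$$\sum_aw_a\frac{f_a(Z)}{U_a^s}\le1+\sum_{i\in T}P_i .$$

*Proof.* Let $z$ be an alternative decision at step $i$. Moving Greedy's decision slightly toward $z$ cannot improve its objective. By concavity,
$$\sum_aw_a\frac{f_a(Y_{i-1}\cup\{z\})-U_a^i}{U_a^i}\le0 .$$
Equivalently,
$$\sum_aw_a\frac{f_a(z\mid Y_{i-1})}{U_a^i}\le P_i, \tag{7}$$
and each numerator vanishes when its denominator does. Monotonicity and submodularity give
$$f_a(Z)\le U_a^s+\sum_{i\in T}f_a(z_i\mid Y_{i-1}).$$
If $U_a^s=0$, the right side is zero. Otherwise, divide by $U_a^s\ge U_a^i$, take the weighted sum over agents, and apply (7). ∎

### 5.2 Prices are bounded on each doubling interval

Let
$$\Lambda(t)=\mathbb E\sum_{\lfloor t/2\rfloor<i\le t}P_i .$$

**Lemma 8.** In random order, $\Lambda(t)\le16$ for every $t\le m$.

The idea is to reshuffle the items. If an agent's utility grows quickly late in one run, her late gains are attractive alternatives early in the reshuffled run. Lemma 7 limits such alternatives. This bounds the later prices by a logarithm of the earlier prices.

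*Proof.* For $t\le32$, there are at most $16$ terms, each at most $1$. Let $t>32$ and proceed by induction. Put
$$s=\lfloor t/2\rfloor,\qquad r=\lfloor s/2\rfloor,\qquad\gamma=\frac{s-r}{t-r}.$$
Checking the four residues of $t$ modulo $4$ gives $\gamma\ge r/(3r+1)\ge8/25$.

Let $\sigma$ be the arrival order. Obtain $\sigma'$ by uniformly reshuffling the items in positions $r+1,\dots,t$. Then $\sigma'$ is also uniformly distributed. Unprimed quantities refer to the run on $\sigma$.

Let $V_a$ and $V_a'$ be agent $a$'s utilities after $s$ steps of the two runs. Let $H$ be the set of positions $i\in(s,t]$ whose items move into $(r,s]$ in $\sigma'$. Let $Z$ be the original run's decisions at the positions in $H$. Define
$$\beta_a=\sum_{s<i\le t}b_a^i,\qquad F_a=\prod_{i\in H}(1-b_a^i),\qquad G_a=1+\frac{f_a(Z)}{V_a'},\qquad Q_a=\Pr[V_a'\le V_a\mid\sigma].$$
We need four facts.

**(i) $\mathbb E\sum_aw_aG_a\le2+\Lambda(s)$.** Apply Lemma 7 to the run on $\sigma'$. The items of $Z$ occupy positions in $(r,s]$ in that run.

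**(ii) $\mathbb E[F_a\mid\sigma]\le e^{-\gamma\beta_a}$.** Attach the number $1-b_a^i$ to each position $i\in(s,t]$, and the number $1$ to each position in $(r,s]$. Then $F_a$ is the product of $s-r$ of these numbers, sampled without replacement. By Maclaurin's inequality, the expected product is at most the corresponding power of their mean:
$$\mathbb E[F_a\mid\sigma]\le\Big(1-\frac{\beta_a}{t-r}\Big)^{s-r}\le e^{-\gamma\beta_a}.$$

**(iii) $\mathbb E\ln(1/Q_a)\le1$.** Condition on the items in all positions outside $(r,t]$. Then $V_a$ and $V_a'$ are independent and identically distributed, and $Q_a$ is their distribution function evaluated at $V_a$. Hence $\Pr[Q_a\le u]\le u$ for all $u\in[0,1]$. Integrating proves the claim.

**(iv) If $V_a'\le V_a$, then $F_aG_a\ge1$.** Submodularity gives $\sum_{i\in H}\Delta_a^i\le f_a(Z)$. If $V_a'=0$, then $f_a(Z)=0$ by Lemma 7, so $F_a=1$.

Otherwise $V_a>0$. For $i\in H$, we have
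$$U_a^{i-1}\ge V_a+\sum_{i'\in H,\ i'<i}\Delta_a^{i'}.$$
Substituting these bounds makes the following product telescope:
$$\frac1{F_a}=\prod_{i\in H}\Big(1+\frac{\Delta_a^i}{U_a^{i-1}}\Big)\le1+\frac{\sum_{i\in H}\Delta_a^i}{V_a}\le G_a .$$

We now combine the facts. By (iv), Cauchy–Schwarz and (ii),
$$Q_a^2\le\Big(\mathbb E\big[\sqrt{F_aG_a}\mid\sigma\big]\Big)^2\le e^{-\gamma\beta_a}\,\mathbb E[G_a\mid\sigma].$$
Thus
$$\gamma\beta_a\le2\ln(1/Q_a)+\ln\mathbb E[G_a\mid\sigma].$$
Take expectations and the weighted average over agents. Facts (i) and (iii), together with Jensen's inequality, give
$$\gamma\Lambda(t)\le2+\ln\big(2+\Lambda(s)\big).$$
By induction, $\Lambda(t)\le\frac{25}8(2+\ln18)<16$. ∎

### 5.3 Completing the proof

Fix a benchmark, that is, one decision for each item. Let $y_{aj}$ be the marginal value to $a$ of its decision on item $j$, when its decisions are added in a fixed order. Then $y_a=\sum_jy_{aj}$ is her benchmark utility. By submodularity, the benchmark's decisions on any set $J$ of items are worth at least $\sum_{j\in J}y_{aj}$ to her.

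For $k\ge0$, let block $k$ consist of the positions in $(\lfloor m/2^{k+1}\rfloor,\lfloor m/2^k\rfloor]$. Let $\kappa_j$ be the block in which item $j$ arrives. Since $\Pr[\kappa_j\ge k]\le2^{-k}$, we have $\mathbb E\kappa_j\le1$.

Apply Lemmas 7 and 8 to the union of blocks $0,\dots,k$:
$$\mathbb E\sum_{a,j}\frac{w_ay_{aj}\mathbf 1[\kappa_j\le k]}{U_a}\le1+16(k+1).$$
Multiply by $2^{-k-1}$ and sum over $k\ge0$ to obtain
$$\mathbb E\sum_{a,j}\frac{w_ay_{aj}\,2^{-\kappa_j}}{U_a}\le33 .$$

If $y_a>0$, then $U_a>0$ in every order by Lemma 7. For these agents, Jensen's inequality gives
$$\mathbb E\frac{2^{-\kappa_j}}{U_a}\ge\frac{2^{-\mathbb E\kappa_j}}{\Gamma_a}\ge\frac1{2\Gamma_a}.$$
Hence $\sum_aw_ay_a/\Gamma_a\le66$. ∎

## 6. One sample: proof of Theorem 4

We return to the additive model. First we turn Lemma 8 into a bound for a single step.

**Lemma 9.** In random order, $\mathbb EP_t\le64/t$.

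*Proof.* Let $x$ be Greedy's choice at step $t$. For $i\le t$, suppose the same item had instead arrived immediately after the first $i-1$ items. Let $x'$ and $P'$ be the resulting choice and price. For every agent,
$$b_a^t=\frac{x_a}{U_a^{t-1}+x_a}\le\frac{x_a+x_a'}{U_a^{i-1}+x_a'}.$$
By (7), $P_t\le2P'$. Since $P'$ has the same distribution as $P_i$, we get $\mathbb EP_t\le2\,\mathbb EP_i$. Average over $\lfloor t/2\rfloor<i\le t$ and apply Lemma 8. ∎

**The algorithm.** Order the indices $[m]$ uniformly at random. For each level $\ell\in\{2,4,8,\dots\}$, let $s=\lfloor m/\ell^2\rfloor$. Let $I_1,\dots,I_{\ell^2}$ be the first $\ell^2$ consecutive blocks of $s$ indices. Run Greedy on the samples indexed by $I_1$, in this order, and call the resulting utility vector $\theta$.

At each level, simulate two rules on the real items.

- **Rule A** chooses what Greedy would choose with current utilities $\theta$. It never updates $\theta$.
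- **Rule B** greedily maximizes $\Phi=\sum_{a:\theta_a>0}w_a(1-e^{-B_a/\theta_a})$, where $B_a$ is agent $a$'s accumulated utility from this rule.

The algorithm takes the convex combination of all these choices, giving coefficient $1/(2\ell)$ to each rule at level $\ell$. These coefficients sum to $1$. All levels with $\ell^2>m$ have $\theta=0$ and coincide, so only $O(\log m)$ simulations are needed.

**Analysis.** Let $y$ be a Nash-optimal benchmark, chosen as a function of the real items. Fix a level $\ell$. Let $A_a$ and $B_a$ be the final utilities from its two rules, and put $y_a'=\sum_{j\notin I_1}y_{aj}$.

For the analysis, run Greedy separately on the real items of each of $I_2,\dots,I_{\ell^2}$, in the random index order. Let $z$ be the sum of the resulting utility vectors. We bound the expected total weight of four kinds of agents.

1. **Agents with $z_a<\ell\theta_a$.** Samples and real items have the same distributions, so the $\ell^2$ block outcomes, including $\theta$, are exchangeable. The probability that fewer than $\ell$ other blocks give $a$ at least $\theta_a$ is at most $\ell/\ell^2$. Thus these agents have expected weight at most $1/\ell$.

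2. **Agents with $z_a\ge\ell\theta_a$ and $B_a<\theta_a$.** The vector $z$ comes from feasible choices $z_j$ on distinct real items. By first-order optimality and concavity, $\langle\nabla\Phi,z_j\rangle$, evaluated just after Rule B processes $j$, is at most that step's increase in $\Phi$. The gradient only decreases afterwards, and $\Phi\le1$. Hence, in every arrival order,
$$\sum_{a:\theta_a>0}w_a\,e^{-B_a/\theta_a}\,\frac{z_a}{\theta_a}\le1 .$$
These agents therefore have weight at most $e/\ell$.

3. **Agents with $y_a'<y_a/2$.** The set $I_1$ is independent of $y$ and contains each index with probability at most $1/\ell^2$. By Markov's inequality, their expected weight is at most $2/\ell^2\le1/\ell$.

4. **Agents with $y_a'>\frac12\ell^3(\theta_a+A_a)$.** Consider the samples of $I_1$ followed by the real item at any fixed later position of the index order. This sequence is distributed as the first $s+1$ items of a randomly ordered instance. By (7) and Lemma 9,
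$$\mathbb E\sum_aw_a\frac{y_a'}{\theta_a+A_a}\le\frac{64m}{s+1}\le64\ell^2 .$$
Their expected weight is at most $128/\ell$.

Every other agent satisfies
$$U_a\ge\frac{A_a+B_a}{2\ell}\ge\frac{A_a+\theta_a}{2\ell}\ge\frac{y_a}{2\ell^4}.$$
Therefore, for every $k\ge1$,
$$\mathbb E\sum_aw_a\mathbf 1\big[y_a>2\cdot16^k\,U_a\big]\le133\cdot2^{-k}.$$

The series $\sum_k16^{k/5}2^{-k}$ converges, so $\mathbb E\sum_aw_a(y_a/U_a)^{1/5}\le C$ for an absolute constant $C$. With probability at least $1-\delta$, the sum is at most $C/\delta$. In that event, AM–GM gives $\mathrm{OPT}\le(C/\delta)^5M_0(U)$. ∎

## 7. Consequences and open questions

**Unknown i.i.d. items.** Conditioned on the multiset of items, an i.i.d. sequence is in random order. Theorem 1 therefore gives $\mathbb EM_0(U)\ge\mathbb E[\mathrm{OPT}]/e$ for every distribution and horizon, with neither known to the algorithm.

**The core.** Proportional fairness implies core stability by a standard argument (see [16]). No nonempty coalition $T$ has a benchmark $y$ such that $w(T)\,y_a>e\,\mathbb EU_a$ for every $a\in T$, where $w(T)=\sum_{a\in T}w_a$. Since $\Gamma_a\le\mathbb EU_a$, such a coalition would contradict (1). Thus the expected utilities lie in the $e$-approximate core.

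**Indivisible goods, up to one good.** Simulate the fractional algorithm, and independently give each good $j$ to agent $a$ with probability equal to her share $\xi_{aj}$. Let $W_a$ be her resulting value, and let $W_a^+$ add the best good she did not receive, if there is one.

Let $W_a^{-j}$ be her value from goods other than $j$. Then $W_a^+\ge W_a^{-j}+v_{aj}$ for every $j$. For a fixed arrival order with $U_a>0$, independence gives
$$\mathbb E\frac{U_a}{W_a^+}\le\sum_j\xi_{aj}\,\mathbb E\frac{v_{aj}}{W_a^{-j}+v_{aj}}=\mathbb E\sum_{j\text{ given to }a}\frac{v_{aj}}{W_a}\le1 .$$
Hence $\mathbb E\ln W_a^+\ge\ln U_a$. It follows that $\mathbb EM_0(W^+)\ge\mathrm{OPT}/e$, even against the fractional optimum.

**Open questions.** The algorithm of Theorem 1 solves exponentially many concave programs. Can the ratio $e$ be attained in polynomial time? What is the exact ratio of Greedy? Our lower bound for $p<0$ uses unequal total values, so it does not determine the random-order ratios under the normalization of [1, 3].

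## References

1. Z. Huang, C. S. Lee, X. Shu, Z. Wang. The long arm of Nashian allocation in online $p$-mean welfare maximization. ICALP 2025.
2. S. Banerjee, V. Gkatzelis, A. Gorokh, B. Jin. Online Nash social welfare maximization with predictions. SODA 2022.
3. S. Barman, A. Khan, A. Maiti. Universal and tight online algorithms for generalized-mean welfare. AAAI 2022.
4. N. R. Devanur, K. Jain. Online matching with concave returns. STOC 2012.
5. Z. Huang, M. Li, X. Shu, T. Wei. Online Nash welfare maximization without predictions. WINE 2023.
6. M. Hajiaghayi, M. Khani, D. Panigrahi, M. Springer. Online algorithms for the Santa Claus problem. NeurIPS 2022.
7. S. Cohen, N. Agmon. Near-optimal online resource allocation in the random-order model. AAMAS 2024.
8. Y. Gao, A. Peysakhovich, C. Kroer. Online market equilibrium with application to fair division. NeurIPS 2021.
9. Z. Yang, R. Kumar, C. Kroer. Online generalized-mean welfare maximization: Achieving near-optimal regret from samples. arXiv:2602.10469, 2026.
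10. P. Dütting, M. Feldman, M. Molina. Fair prophets. arXiv:2609.21826, 2026.
11. T. Kesselheim, K. Radke, A. Tönnis, B. Vöcking. An optimal online algorithm for weighted bipartite matching and extensions to combinatorial auctions. ESA 2013.
12. K. Bérczi, S. Dughmi, V. Livanos, J. A. Soto, V. Verdugo. The strong secretary conjecture is true for linear matroids. arXiv:2609.20797, 2026.
13. S. M. Samuels. Minimax stopping rules when the underlying distribution is uniform. *Journal of the American Statistical Association* 76, 1981.
14. P. Azar, R. Kleinberg, S. M. Weinberg. Prophet inequalities with limited information. SODA 2014.
15. R. Freeman, S. M. Zahedi, V. Conitzer. Fair and efficient social choice in dynamic settings. IJCAI 2017.
16. B. Fain, A. Goel, K. Munagala. The core of the participatory budgeting problem. WINE 2016.
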